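\documentclass{amsart}
\usepackage[left=2.65cm,right=2.65cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\ii{\mathrm{i}}
\def\cX{\mathcal{X}}
\def\cD{\mathcal{D}}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\bn{\mathbf{n}}
\def\be{\mathbf{e}}
\def\Oan{O_{\mathrm{an}}}
\def\Of{O_{\mathrm{f}}}
\def\rw{\mathrm{w}}
\def\rc{\mathrm{c}}
\def\ra{\mathrm{a}}
\def\eps{\varepsilon}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\curl{curl}
\DeclareMathOperator\Id{Id}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Real{Re}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
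\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Sharp H\"older exponents in ideal MHD]{Sharp H\"older exponents for the conservation of energy\\ and cross helicity in ideal MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct weak solutions of the 3D ideal MHD equations on $\TT^3$ with $v\in C^\alpha$, $B\in C^\beta$, nonzero magnetic helicity and arbitrary smooth positive Els\"asser energies, whenever $\min\{2\alpha+\beta,\alpha+2\beta\}<1$. In particular, a solution with almost Lipschitz velocity can dissipate energy. In the same range we obtain compactly supported dissipative solutions on $\RR^3$ whose magnetic field stays close to a given one. For every $\beta<1/3$ we also find solutions with smooth velocity and $B\in C^\beta$ that conserve the energy but not the cross helicity. It follows that the known criteria for the conservation of these two quantities are sharp for all pairs of exponents off the critical lines. The proof uses a convex integration scheme in which the derivatives along the flow and along the magnetic field play interchangeable roles.
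\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The velocity $v$, the magnetic field $B$ and the pressure $p$ of an incompressible, inviscid and perfectly conducting fluid obey the ideal magnetohydrodynamics (MHD) equations
\begin{equation}\label{MHD}
\begin{aligned}
&\partial_tv+\Div(v\otimes v-B\otimes B)+\nabla p=0,\\
&\partial_tB+\curl(B\times v)=0,\\
&\Div v=\Div B=0.
\end{aligned}
\end{equation}
We consider fields of zero mean on $\TT^3:=(\RR/2\pi\ZZ)^3$ and compactly supported fields on $\RR^3$. A weak solution is a continuous pair $(v,B)$ that satisfies \eqref{MHD} in the sense of distributions, the first equation being tested against divergence-free fields. H\"older regularity always refers to space and time.

\subsection{Conservation laws}

Smooth solutions conserve the total energy, the cross helicity and the magnetic helicity,
\[
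\cE:=\int\big(|v|^2+|B|^2\big)\,dx,\qquad \cH_\times:=\int v\cdot B\,dx,\qquad \cH:=\int A\cdot B\,dx,
\]
where $\curl A=B$. The combinations $\cE\pm2\cH_\times=\int|v\pm B|^2dx$ are the Els\"asser energies.

Every continuous weak solution conserves $\cH$ \cite{KL}. For the other two quantities, suppose that $v\in C^\alpha$ and $B\in C^\beta$. The commutator estimate of Constantin, E and Titi \cite{CET} bounds the flux of energy through a small scale $s$ by $C(s^{3\alpha-1}+s^{\alpha+2\beta-1})$, and that of cross helicity by $C(s^{3\beta-1}+s^{2\alpha+\beta-1})$. This gives the following criteria, which go back to Caflisch, Klapper and Steele \cite{CKS} (see also \cite{KL} and \cite[Section 1.1]{GS2}):
\begin{align}
\cE\text{ is conserved if }&\ \min\{3\alpha,\ \alpha+2\beta\}>1,\label{rigE}\\
\cH_\times\text{ is conserved if }&\ \min\{3\beta,\ 2\alpha+\beta\}>1.\label{rigH}
\end{align}
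The analogue of Onsager's conjecture proposed in \cite{BVsurvey} concerns their sharpness on the diagonal $\alpha=\beta$. This paper concerns the whole square $0<\alpha,\beta<1$.

\subsection{Non-conservative solutions}

For the Euler equations, the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS} led to Isett's non-conservative solutions of class $C^\alpha$ for all $\alpha<1/3$ \cite{Isett}. Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV} then showed that the energy profile can be prescribed.

For MHD, solutions with a translation symmetry and zero helicity were found by Bronzi, Lopes Filho and Nussenzveig Lopes \cite{BLN} and, for all H\"older exponents below $1/3$, by Miao, Nie and Ye \cite{MNY}. Without symmetry, Beekie, Buckmaster and Vicol \cite{BBV} obtained finite energy solutions that do not conserve $\cH$. Faraco, Lindberg and Sz\'ekelyhidi \cite{FLS21,FLS24} obtained bounded solutions that conserve neither $\cE$ nor $\cH_\times$.

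The first continuous examples with nonzero helicity are due to Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}. They have $\alpha=\beta=1/200$, compact support in $\RR^3$, strictly decreasing energy, nonconstant cross helicity, and an initial magnetic field close to any given one. On $\TT^3$, Giardi and Sz\'ekelyhidi reached all exponents below $1/5$ in \cite{GS1}, and they recently settled the diagonal conjecture in \cite{GS2}. More precisely, \cite[Theorem 1.2]{GS2} provides solutions with nonzero helicity that conserve neither $\cE$ nor $\cH_\times$, with additional regularity along the magnetic lines, when
\begin{equation}\label{GSrange}
\alpha<\tfrac13,\qquad \beta<\tfrac12,\qquad 2\alpha+\beta<1.
\end{equation}
That theorem does not cover $\alpha\ge1/3$ or $\beta\ge1/2$, and it does not assert that the energy decreases.

\subsection{Main results and strategy of the proof}

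By \eqref{rigE} and \eqref{rigH}, at least one of $\cE$ and $\cH_\times$ is conserved if $2\alpha+\beta$ and $\alpha+2\beta$ both exceed $1$. We show that neither is constrained when
\begin{equation}\label{range}
\min\{2\alpha+\beta,\ \alpha+2\beta\}<1.
\end{equation}

\begin{theorem}\label{T.torus}
Let $T>0$ and let $\alpha,\beta\in(0,1)$ satisfy \eqref{range}. Given $e,h\in C^\infty([0,T])$ with $e>2|h|$, there is a weak solution of \eqref{MHD} on $\TT^3\times[0,T]$ with $v\in C^\alpha$ and $B\in C^\beta$ such that:
\begin{enumerate}
\item $\cE(t)=e(t)$ and $\cH_\times(t)=h(t)$ for all $t\in[0,T]$,
\item $B$ vanishes nowhere and its helicity is a nonzero constant.
\end{enumerate}
\end{theorem}

The hypothesis $e>2|h|$ only says that the Els\"asser energies are positive. The construction can be localized, and this extends the main theorem of \cite{EPP} to the range \eqref{range}.

\begin{theorem}\label{T.compact}
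Let $T>0$ and let $\alpha,\beta\in(0,1)$ satisfy \eqref{range}. Given a divergence-free $\bar B_0\in C^\infty_c(\RR^3,\RR^3)$ and $\eps>0$, there is a compactly supported weak solution on $\RR^3\times[0,T]$ with $v\in C^\alpha$ and $B\in C^\beta$ such that:
\begin{enumerate}
\item $\cE$, $\cH_\times$ and both Els\"asser energies are strictly decreasing,
\item $\|B-\bar B_0\|_{C^\beta(\RR^3\times[0,T])}<\eps$,
\item if $\bar B_0$ has nonzero helicity, then $B$ has the same helicity.
\end{enumerate}
\end{theorem}

The cross helicity can also vary when the velocity is smooth.

\begin{theorem}\label{T.smooth}
Let $T>0$ and $0<\beta<1/3$. There is a weak solution on $\TT^3\times[0,T]$ with $v\in C^\infty$, $B\in C^\beta$ and nonzero helicity, whose energy is constant and whose cross helicity is strictly decreasing.
\end{theorem}

Combined with known results for the Euler equations, these theorems show that each of the two criteria is sharp.

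\begin{corollary}\label{C.sharp}
Let $\alpha,\beta\in(0,1)$, and consider the weak solutions on $\TT^3\times[0,T]$ with $v\in C^\alpha$, $B\in C^\beta$ and nonzero helicity.
\begin{enumerate}
\item If $\min\{3\alpha,\alpha+2\beta\}<1$, one of them has strictly decreasing energy.
\item If $\min\{3\beta,2\alpha+\beta\}<1$, one of them has strictly decreasing cross helicity.
\end{enumerate}
\end{corollary}

\begin{remark}
We prove nothing when one of these minima equals $1$. That case includes the endpoint $\alpha=\beta=1/3$.
\end{remark}

Several ingredients of the proof come from earlier work. As in \cite{EPP}, we relax only the momentum equation, we modify the fields by volume-preserving diffeomorphisms, and we correct the angular momentum in order to localize the stress (see also \cite{IO}). As in \cite{GS1,GS2}, the diffeomorphisms are flows of divergence-free fields, we use coordinates that straighten both $\partial_t+v\cdot\nabla$ and $B\cdot\nabla$, and these two derivatives have separate scales. We keep different waves apart by oscillating cutoffs and compensate with a linear corrector. This idea is due to Giri and Radu \cite{GR}, has antecedents in \cite{BV,CL}, and was adapted to MHD in \cite{GS1,GS2}.

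In the latter works the oscillating cutoffs are functions of time, and the stress is cancelled by the velocity. To reach $\alpha>1/3$ it has to be cancelled by the magnetic field, while the perturbation varies slowly along the flow. Our main new ingredient is a family of cutoffs that oscillate across the magnetic lines and, at the same time, along either one of the two derivatives above. Their corrector is then given by a finite sum of explicit, compactly supported terms. No evolution equation has to be solved for it, so time plays no special role, and the same argument treats the velocity-dominated case, the magnetically dominated case and the static case $v=0$. The static case produces a steady Euler flow $B$ of class $C^\beta$ in a solid torus, and Theorem \ref{T.smooth} follows by surrounding it with smooth Alfv\'en waves.

Two further devices keep the proof short. We propagate Gevrey bounds on all derivatives. A loss of finitely many derivatives then costs only a constant, and the subsolution never has to be mollified. We also allow nonsymmetric stresses within each step, and restore the symmetry once at its end.

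\subsection{Organization of the paper}
Section \ref{S.overview} sets up the scheme and states the inductive step, Proposition \ref{P.step}. The new subsolution is constructed in Section \ref{S.construction}. Sections \ref{S.diffeo}--\ref{S.stress} contain the estimates on the diffeomorphism, the fields and the stress, and Section \ref{S.final} completes the step. The main results are deduced in Section \ref{S.proofs}. Three appendices treat Gevrey bounds, the divergence equation and the adapted coordinates.

\section{Overview of the convex integration scheme}\label{S.overview}

\subsection{Basic ideas}

We write $u=(u_0,u_1):=(v,B)$ and
\[
Z_0:=\partial_t+v\cdot\nabla,\qquad Z_1:=B\cdot\nabla,\qquad \cD(u):=Z_0u_0-Z_1u_1.
\]
The indices $k,l$ range over $\{0,1\}$. The operators $\nabla$, $D$, $\Div$ and $\curl$ act in space, and the divergence of a matrix is taken row by row. For divergence-free fields, the second equation in \eqref{MHD} says that $Z_0$ and $Z_1$ commute.

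\begin{definition}
A \emph{subsolution} is a smooth tuple $(v,B,p,R)$, with $R$ a symmetric matrix, such that
\[
\cD(u)+\nabla p=\Div R,\qquad [Z_0,Z_1]=0,\qquad \Div v=\Div B=0.
\]
It is \emph{static} if $v=0$ and $B,p,R$ do not depend on $t$.
\end{definition}

Let $\phi$ be a time-dependent diffeomorphism with $\det D\phi=1$. We regard it as a map of spacetime that preserves $t$, and we denote by $\phi[u]$ the pair associated with $\phi_*Z_0$ and $\phi_*Z_1$. Thus $\phi[u]_k\circ\phi=Z_k\phi$. The new fields are divergence-free, and the new derivatives still commute. Spatial vector fields $W$, vector potentials $\Theta$ and matrices $S$ are pushed forward by
\[
\phi_*W:=(D\phi\,W)\circ\phi^{-1},\qquad \phi_*\Theta:=(D\phi^{-\top}\Theta)\circ\phi^{-1},\qquad \phi_*S:=(D\phi\,S\,D\phi^\top)\circ\phi^{-1}.
\]
Then $\curl\phi_*\Theta=\phi_*\curl\Theta$, and $\phi[u+W]=\phi[u]+\phi_*W$ for a pair $W=(W_0,W_1)$. The Lie derivative of a potential is $\cL_k\psi:=Z_k\psi+(Du_k)^\top\psi$, and we set $\cL\psi:=(\cL_0\psi,\cL_1\psi)$.

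\begin{lemma}\label{L.push}
Let $\psi$ be a compactly supported potential, and let $\phi_s$ be the flow of $\xi:=\curl\psi$ with $t$ frozen. Then $\phi_1[u]=u+W$, where
\[
W_k=\int_0^1(\phi_s)_*[Z_k,\xi]\,ds=\curl\Theta_k,\qquad \Theta_k:=\int_0^1(\phi_s)_*\cL_k\psi\,ds.
\]
\end{lemma}
\begin{proof}
We have $\frac d{ds}(\phi_s)_*Z_k=(\phi_s)_*[Z_k,\xi]$, and $[Z_k,\xi]=\curl\cL_k\psi$ because $\Div u_k=0$.
\end{proof}

For a vector $E$, let $\mathsf A(E)$ be the antisymmetric matrix with $\mathsf A(E)\bn=\bn\times E$ for all $\bn$. Note that $\Div\mathsf A(E)=\curl E$. Given a pair of potentials $\Theta$, let $\mathsf N_k$ be the matrix whose $i$th row is $\Theta_k\times\nabla(u_k)_i$, and put
\begin{equation}\label{defT}
\cT_u(\Theta):=\sum_k(-1)^k\big(\mathsf A(Z_k\Theta_k)+\mathsf N_k+\mathsf N_k^\top\big).
\end{equation}

\begin{lemma}\label{L.momentum}
If $W_k=\curl\Theta_k$ with $\Theta_k$ compactly supported, then
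\[
\cD(u+W)=\cD(u)+\Div\Big(\cT_u(\Theta)+\sum_k(-1)^kW_k\otimes W_k\Big).
\]
The antisymmetric part of $\int\cT_u(\Theta)\,dx$ is $\mathsf A\big(\frac d{dt}\int\Theta_0\,dx\big)$.
\end{lemma}
\begin{proof}
The terms linear in $W$ are $\sum_k(-1)^k(Z_kW_k+W_k\cdot\nabla u_k)$. The identity follows from
\begin{gather*}
\curl(Z_k\Theta_k)=Z_kW_k+\sum_i\nabla(u_k)_i\times\partial_{x_i}\Theta_k,\\
\Div\mathsf N_k^\top=-\sum_i\nabla(u_k)_i\times\partial_{x_i}\Theta_k,\qquad \Div\mathsf N_k=W_k\cdot\nabla u_k.
\end{gather*}
The last claim holds because $\int u_k\cdot\nabla\Theta_k\,dx=0$.
\end{proof}

We write $S\equiv S'$ if each row of $S-S'$ is the curl of a compactly supported field. In this case $S$ and $S'$ have the same divergence and the same spatial integral.

The following count motivates the parameters; it is not used in the proofs. Suppose that $u_k$ has frequency $\lambda$ and gradient $\lambda^{1-\gamma_k}$, and that the next frequency is $\Lambda\lambda$. A displacement of length $\ell$ that oscillates with frequency $\mu_k$ along $Z_k$ changes $u_k$ by $\mu_k\ell$, and we want this to be $(\Lambda\lambda)^{-\gamma_k}$. To follow the geometry of $u$ we need $\mu_k\ge\lambda^{1-\gamma_k}$, that is, $\lambda\ell\le\Lambda^{-\max\gamma_k}$. On the other hand, $\cT_u(\Theta)$ is $(\Lambda\lambda\ell)^{-1}$ times the quadratic term, and the stress must decrease by the factor $\Lambda^{-2\min\gamma_k}$. There is room for both requirements when $2\min\gamma_k+\max\gamma_k<1$, which is \eqref{range}.

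\subsection{Gevrey bounds}

A \emph{frame} $\cX$ is a finite family of vector fields, not necessarily independent. We set
\[
\|f\|_\cX:=\sup_{n\ge0}\ \sup_{X_1,\dots,X_n\in\cX}\frac{\|X_1\cdots X_nf\|_{L^\infty}}{n!^2},
\]
and we write $f=O_\cX(A)$ if there is a constant $C$ such that
\[
|X_1\cdots X_nf|\le C^{n+1}n!^2A\qquad\text{for all }n\ge0\text{ and }X_1,\dots,X_n\in\cX.
\]
Constants never depend on the large parameter $a$ introduced below, on the step $q$, on the subsolution or on the index of a wave. A \emph{Gevrey function} is a function that is $O(1)$ for the usual partial derivatives. This class contains bump functions.

We use the following rules, which are proved in Lemma \ref{L.calculus}, mostly without comment. The bounds are stable under sums, products, application of a field of $\cX$, and composition with Gevrey functions. If every field of $\cX'$ is a combination of fields of $\cX$ with coefficients $O_\cX(1)$, then $f=O_\cX(A)$ implies $f=O_{\cX'}(A)$.

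\subsection{Inductive hypotheses}

Let $U$ be a bounded open subset of $\RR^3$ or an open subset of $\TT^3$. Let $\Omega_0\subset U$ be the closure of a connected open set with smooth boundary. The choice $U=\Omega_0=\TT^3$ is allowed. Until Section \ref{S.proofs}, all norms are taken on $U\times[0,T]$ and all spatial integrals on $U$. We also fix $M\ge2$.

Write $\{d,d'\}=\{0,1\}$. The field $u_d$ will be the one that cancels the stress. Fix exponents with
\begin{equation}\label{exponents}
0<\gamma_d<\gamma_{d'}<\kappa<1-2\gamma_d,
\end{equation}
and then $b>1$ so close to $1$ that
\begin{equation}\label{choiceb}
b-1<\min\{\gamma_d,\gamma_{d'}-\gamma_d\},\qquad b(\gamma_0+\gamma_1)<\min\{2\kappa,1\},\qquad 2b\gamma_d<1-\kappa.
\end{equation}
For a small $\tau>0$ and a large $a$, define
\begin{gather*}
\lambda_q:=a^{b^q},\qquad \Lambda_q:=\lambda_{q+1}/\lambda_q,\qquad \Gamma_q:=\Lambda_q^\tau,\qquad r_q:=1/\log\lambda_q,\\
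\omega_{k,q}:=\lambda_q^{1-\gamma_k},\qquad w_{k,q}:=\lambda_{q+1}^{-\gamma_k},\qquad \delta_q:=w_{d,q}^2.
\end{gather*}
Let $\Omega_{q+1}$ be the closed $3r_q$-neighborhood of $\Omega_q$. Since $\sum_qr_q\to0$ as $a\to\infty$, all these sets lie in a fixed compact subset of $U$.

To a subsolution $(v_q,B_q,p_q,R_q)$, with $u^q=(v_q,B_q)$, we attach the frame
\[
\cX_q:=\{\lambda_q^{-1}\partial_{x_i},\ \omega_{0,q}^{-1}Z_0,\ \omega_{1,q}^{-1}Z_1\},
\]
the norm $\|\cdot\|_q:=\|\cdot\|_{\cX_q}$, and the functions $\cE_q(t):=\int(|v_q|^2+|B_q|^2)\,dx$ and $\cH_{\times,q}(t):=\int v_q\cdot B_q\,dx$. The norm of a function of $t$ alone does not depend on the subsolution. We are given target profiles $e_q(t)$, $h_q(t)$ with
\begin{equation}\label{targets}
\|e_{q+1}-e_q\|_{q+1}+\|h_{q+1}-h_q\|_{q+1}\le\lambda_{q+2}^{-3}.
\end{equation}
The inductive hypotheses are
\begin{gather}
\|u^q_k\|_q\le M-2^{-q},\qquad \|\nabla u^q_k\|_q\le\omega_{k,q},\qquad |B_q|\ge(1+2^{-q})/M,\label{H1}\\
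\supp R_q\subset\Omega_q\times[0,T],\qquad \|R_q\|_q\le\delta_q/\Gamma_q,\label{H2}\\
\|e_q-\cE_q-\delta_q\|_q\le\delta_q/\Gamma_q,\qquad \|h_q-\cH_{\times,q}\|_q\le w_{0,q}w_{1,q}/\Gamma_q.\label{H3}
\end{gather}

\begin{proposition}\label{P.step}
Fix $U,\Omega_0,T,M$ and exponents as in \eqref{exponents}--\eqref{choiceb}. If $\tau$ is small enough and then $a$ is large enough, the following holds for all $q\ge0$ and all targets satisfying \eqref{targets}.

Given a subsolution satisfying \eqref{H1}--\eqref{H3}, there is a subsolution satisfying these conditions with $q+1$ in place of $q$. One has $u^{q+1}=\phi[u^q]$ for a volume-preserving diffeomorphism $\phi$. The increments $u_k^{q+1}-u_k^q$ are curls of fields supported in $\Omega_{q+1}\times[0,T]$, the function $p_{q+1}-p_q$ is supported there too, and
\begin{equation}\label{increments}
|u_k^{q+1}-u_k^q|+\lambda_{q+1}^{-1}|\nabla_{x,t}(u_k^{q+1}-u_k^q)|\le Cw_{k,q},\qquad |p_{q+1}-p_q|\le C\delta_q.
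\end{equation}

If $d=1$, the same is true within the class of static subsolutions, with \eqref{H3} omitted from the hypotheses and from the conclusion.
\end{proposition}

Sections \ref{S.construction}--\ref{S.final} prove this proposition. There we drop the index $q$ from $\lambda,\Lambda,\Gamma,r,\omega_k,w_k,\delta$ and from the subsolution. All inequalities are asserted for $a$ large, uniformly in $q$.

\section{Construction of the new subsolution}\label{S.construction}

\subsection{Preliminaries}

The following lemma provides coordinates adapted to $Z_0$ and $Z_1$. It is proved in Appendix \ref{A.charts}, and its constants depend only on $M$.

\begin{lemma}\label{L.charts}
There are an integer $J=J(M)$, a finite set of points $P$ of spacetime and cutoffs $\chi_P=O_{\cX_q}(1)$ with the following properties. We use the indices $j=(P,n,\iota)$, where $1\le n\le6$ and $\iota=\pm1$. We call $j'=(P',n',\iota')\ne j$ a neighbor of $j$, and write $j'\sim j$, if $\supp\chi_P$ meets $\supp\chi_{P'}$.
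\begin{enumerate}
\item The function $\chi^2:=\sum_P\chi_P^2$ equals $1$ on $\Omega_q\times[0,T]$. The spatial projection of $\Sigma:=\bigcup_P\supp\chi_P$ lies in the $r$-neighborhood of $\Omega_q$.
\item Each $j$ has a chart $(y_1,y_2,z,t)$, independent of $\iota$, in which
\[
Z_0=\partial_t,\qquad Z_1=\partial_z,\qquad \det(\partial_{y_1},\partial_{y_2},\partial_z)=1.
\]
The Cartesian components of $\partial_{y_1},\partial_{y_2},\nabla y_1,\nabla y_2,\nabla z$ are $O(1)$, both for $\cX_q$ and for the frame $\{\lambda^{-1}\partial_{y_i},\omega_k^{-1}Z_k\}$. We denote the vector field $\partial_{y_2}$ by $\zeta_j$.
\item The charts of $j$ and of its neighbors contain $\supp\chi_P$ and its spatial translates by vectors of length at most $c/\lambda$, for some $c>0$.
\item There is a coloring $j\mapsto m(j)\in\{1,\dots,J\}$ that is injective on each set $\{j\}\cup\{j':j'\sim j\}$.
\item Near $\supp\chi_P$, every symmetric matrix can be written as $S=\sum_nL_{P,n}(S)\,\zeta_j\otimes\zeta_j$. The linear forms $L_{P,n}$ have coefficients $O_{\cX_q}(1)$, and $L_{P,n}(\Id)\ge1/4$.
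\end{enumerate}
\end{lemma}

In a formula with an index $j$, the coordinates are those of its chart. The coordinate fields $\partial_{y_i}$ are divergence-free, and
\begin{equation}\label{curlz}
\curl(f\nabla z)=(\partial_{y_2}f)\,\partial_{y_1}-(\partial_{y_1}f)\,\zeta_j.
\end{equation}
By (iv), at most $J$ indices are active at any point, so summing over $j$ only changes constants.

The parameters of the step are $N:=\lceil2/\tau\rceil$ and
\begin{gather*}
\ell:=\lambda^{-1}\Lambda^{-\kappa},\quad \mu_k:=w_k/\ell,\quad \Xi:=\Gamma^{J+1},\quad \nu_k:=\mu_k/\Xi,\quad \lambda_*:=\Xi\lambda,\quad \lambda_\sharp:=\lambda_{q+1}/\Gamma,\\
\eps_1:=\Xi^3\lambda\ell=\Xi^3\Lambda^{-\kappa},\qquad \eps_2:=(\lambda_\sharp\ell)^{-1}=\Gamma\Lambda^{\kappa-1},\qquad \eps_3:=\eps_1^2+\eps_1\eps_2.
\end{gather*}
Note that $\Lambda=\lambda^{b-1}$, $\mu_k=\omega_k\Lambda^{\kappa-\gamma_k}$ and $w_{k,q+1}=w_k\Lambda^{-b\gamma_k}$. Comparing exponents, we see from \eqref{exponents} and \eqref{choiceb} that, for $\tau$ small,
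\begin{gather}
1/r\le\omega_k\le\nu_k\le\mu_k\le\lambda,\qquad w_{d'}\le w_d/\Lambda,\qquad w_{d'}^2\le\eps_2\delta,\label{par1}\\
\eps_1,\eps_2\le\Gamma^{-1},\qquad \lambda_*\ell\le\eps_1,\qquad \lambda_*/\lambda_\sharp\le\eps_1\eps_2,\qquad \Xi^2\Gamma^{-N}\le\eps_1^2,\label{par2}\\
\Gamma^4(\eps_1^2+\eps_2)\,\delta\le\delta_{q+1},\qquad \Gamma^4\eps_3\,w_0w_1\le w_{0,q+1}w_{1,q+1}.\label{par3}
\end{gather}

We use the following classes, each listed with its frame:
\begin{align*}
&O_m\ \ (0\le m\le J):&&\Gamma^{-m}\{\lambda^{-1}\partial_{x_i},\ \nu_k^{-1}Z_k\},\\
&O_*:&&\{\lambda_*^{-1}\partial_{x_i},\ \mu_k^{-1}Z_k\},\\
&\Oan\ \ \text{(anisotropic, in one chart)}:&&\{\lambda_\sharp^{-1}\partial_{y_1},\ \lambda_*^{-1}\partial_{y_2},\ \mu_k^{-1}Z_k\},\\
&\Of\ \ \text{(fast)}:&&\{\lambda_\sharp^{-1}\partial_{x_i},\ \mu_k^{-1}Z_k\}.
\end{align*}
By Lemma \ref{L.charts}(ii) and \eqref{par1}, replacing $\partial_{x_i}$ by $\partial_{y_i}$ does not change $O_m$ or $O_*$ in a chart, and
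\[
O_{\cX_q}\subset O_0\subset\dots\subset O_J\subset O_*\subset\Oan\subset\Of.
\]
Gevrey functions of $x$ are $O_0(1)$. If $f$ is compactly supported, then $\frac d{dt}\int f\,dx=\int Z_0f\,dx$, so a bound on $f$ in $O_m$, $O_*$ or $\Of$ passes to $\int f\,dx$. For functions of $t$ alone, $\Of$ and $O_*$ coincide.

\subsection{Decomposition of the Reynolds stress}

Put
\[
\mathcal G(t):=\frac{e_q-\cE_q-\delta_{q+1}}{\delta},\qquad \rho(t):=\frac{\mathcal G+(-1)^d\delta^{-1}\int\tr R\,dx}{3\int\chi^2dx}.
\]
By \eqref{H2} and \eqref{H3}, both functions are $O_0(1)$ and bounded below by a positive constant. Let $\eta(t)=O_0(1)$ be a function with $|\eta|\le1/2$, to be chosen in Lemma \ref{L.eta}. For $j=(P,n,\iota)$, write $\iota_j:=\iota$ and define
\[
a_j:=\chi_P\Big(\frac{1+\iota_j\eta}2\Big)^{1/2}\Big(L_{P,n}\big(\rho\Id-(-1)^dR/\delta\big)\Big)^{1/2}.
\]
The radicands are bounded below, so $a_j=O_0(1)$. By construction,
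\begin{gather}
\delta\sum_ja_j^2\,\zeta_j\otimes\zeta_j=\delta\rho\chi^2\Id-(-1)^dR,\label{decomp}\\
\sum_j\int a_j^2|\zeta_j|^2dx=\mathcal G,\qquad \sum_j\iota_j\int a_j^2|\zeta_j|^2dx=\eta\,\mathcal G.\label{traces}
\end{gather}

We now separate the supports. Define the phases
\[
\vartheta_j:=\begin{cases}\Gamma^{m(j)}(\lambda y_1+\nu_0t)&\text{if }d=0,\\ \Gamma^{m(j)}(\lambda y_1+\nu_1z)&\text{if }d=1.\end{cases}
\]
With $m=m(j)$, they satisfy
\begin{equation}\label{phases}
Z_d\vartheta_j=\Gamma^m\nu_d,\qquad Z_{d'}\vartheta_j=0,\qquad \partial_{y_1}\vartheta_j=\Gamma^m\lambda,\qquad \nabla\vartheta_j=\Gamma^m\lambda\,\bn_j,
\end{equation}
where $\bn_j=O_0(1)$ and $|\bn_j|$ is bounded below. Fix $2\pi$-periodic Gevrey functions $g,\tilde g$ with disjoint supports, such that $g^2$ and $\tilde g^2$ have mean $1$. Near $\supp\chi_P$, set
\[
G_j:=g(\vartheta_j)\prod_{j'\sim j}\tilde g(\vartheta_{j'}).
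\]
If $j'\sim j$, then $G_j$ contains the factor $g(\vartheta_j)$ and $G_{j'}$ contains $\tilde g(\vartheta_j)$. Hence \emph{the functions $a_jG_j$ have pairwise disjoint supports}.

An \emph{oscillatory term of size $A$} attached to $j=(P,n,\iota)$ is a product $Sf(\vartheta_{j'})$ in which $j'$ is $j$ or a neighbor of $j$, the coefficient $S=O_{m(j')-1}(A)$ is supported in $\supp\chi_P$, and $f$ is a periodic Gevrey function of zero mean. We denote by $f_n$ the $n$th periodic antiderivative of $f$ with zero mean. An \emph{oscillatory sum} is a sum with a bounded number of such terms for each $j$.

An oscillatory sum of size $A$ is $O_J(A)$. Integrating each term by parts $N$ times in the coordinate $y_1$ of $j'$, we find that
\begin{equation}\label{nonstat}
\text{the spatial integral of an oscillatory sum of size $A$ is $O_J(\Gamma^{-N}A)$.}
\end{equation}
Consider a product $S\prod_{i=1}^nf^{(i)}(\vartheta_{j_i})$, where $S=O_0(A)$ is supported in $\supp\chi_P$, the $f^{(i)}$ are periodic Gevrey functions with means $\bar f^{(i)}$, and $j_1,\dots,j_n$ lists $j$ and its neighbors by increasing color. Then
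\begin{equation}\label{telescope}
S\prod_if^{(i)}(\vartheta_{j_i})-S\prod_i\bar f^{(i)}=\sum_i\Big(S\prod_{i'<i}f^{(i')}(\vartheta_{j_{i'}})\prod_{i'>i}\bar f^{(i')}\Big)\big(f^{(i)}-\bar f^{(i)}\big)(\vartheta_{j_i}),
\end{equation}
and the terms on the right are oscillatory of size $A$. In particular,
\[
S^{\mathrm{osc}}:=(-1)^d\delta\sum_j(G_j^2-1)\,a_j^2\,\zeta_j\otimes\zeta_j
\]
is an oscillatory sum of size $\delta$. It is the error made by inserting the cutoffs $G_j$ in \eqref{decomp}.

\subsection{The corrector}

\begin{lemma}\label{L.corrector}
There are oscillatory sums $\psi^\rc$ and $p^\rc$, of sizes $\Xi^2\ell^2$ and $\delta$, such that
\[
S^{\mathrm{osc}}+\cT_u(\cL\psi^\rc)\equiv p^\rc\Id+O_J(\Gamma^{-N}\delta),
\]
with an error supported in $\Sigma$. Moreover, $\cL_k\psi^\rc$ is an oscillatory sum of size $\Xi^2w_k\ell$.
\end{lemma}
\begin{proof}
Consider one oscillatory term $Sf(\vartheta)$ of size $A$, where the matrix $S$ need not be symmetric. Let $m$ and $\bn$ be as in \eqref{phases}, and put
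\[
E:=\frac{\bn\times S\bn}{|\bn|^2},\qquad \hat p:=\frac{\bn\cdot S\bn}{|\bn|^2},\qquad \psi:=\frac{(-1)^d}{(\Gamma^m\nu_d)^2}\,E\,f_2(\vartheta).
\]
In $\cT_u(\cL\psi)$, the term in which two derivatives $Z_d$ fall on the phase is $\mathsf A(E)f(\vartheta)$. In every other term, at least one factor $\Gamma^m\nu_d$ is replaced by a derivative $Z_k$ of an $O_{m-1}$ coefficient or by $\nabla u_k$. Each of these costs at most $\Gamma^{m-1}\nu_d$. Hence
\[
Sf(\vartheta)+\cT_u(\cL\psi)=\hat pf(\vartheta)\Id+S'f(\vartheta)+(\text{oscillatory terms of size }A/\Gamma),
\]
where $S':=S+\mathsf A(E)-\hat p\Id$. Since $\bn\times E=\hat p\,\bn-S\bn$, we have $S'\bn=0$. The rows of $S'$ can therefore be written as $S_i'=\bn\times Q_i$, with $Q_i:=S_i'\times\bn/|\bn|^2=O_{m-1}(A)$. Thus
\[
S_i'f(\vartheta)=(\Gamma^m\lambda)^{-1}\big(\curl(f_1(\vartheta)Q_i)-f_1(\vartheta)\curl Q_i\big),
\]
and the last term is oscillatory of size $A/\Gamma$.

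Apply this to every term of $S^{\mathrm{osc}}$, then to every remainder, and so on $N$ times. Let $\psi^\rc$ and $p^\rc$ be the sums of the resulting $\psi$ and $\hat pf(\vartheta)$. Their sizes are as claimed because $\delta/\nu_d^2=\Xi^2\ell^2$. The last assertion follows from \eqref{phases} and $\mu_k\ell=w_k$.
\end{proof}

\subsection{The waves}

Define
\[
\theta_j:=\lambda_\sharp y_1+\mu_0t+\iota_j\mu_1z,\qquad \mu_{kj}:=Z_k\theta_j,
\]
so that $\mu_{0j}=\mu_0$ and $\mu_{1j}=\iota_j\mu_1$. The main perturbation has the potential $\psi^\rw:=\sum_jH_j\nabla z$, where
\[
H_j:=\frac{\sqrt2\,\ell}{\lambda_\sharp}\Real\big(A_je^{\ii\theta_j}\big),\qquad A_j:=\sum_{n=0}^{N-1}\big(\ii\mu_{dj}^{-1}Z_d\big)^n(a_jG_j).
\]
Setting $A_{kj}:=(1-\ii\mu_{kj}^{-1}Z_k)A_j$, we have
\begin{equation}\label{ZH}
Z_kH_j=\frac{\sqrt2\,\ell\mu_{kj}}{\lambda_\sharp}\Real\big(\ii A_{kj}e^{\ii\theta_j}\big).
\end{equation}
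The operator $\mu_k^{-1}Z_k$ gains a factor $\Gamma^{-1}$ in the class $O_J$, and for $k=d$ the sum telescopes. Hence
\begin{equation}\label{Akj}
A_j=O_J(1),\qquad A_{kj}=O_J(1),\qquad A_{dj}=a_jG_j+O_J(\Gamma^{-N}).
\end{equation}

The function $\eta$ controls the cross helicity. We choose it by a finite iteration, in the spirit of K\"all\'en \cite{Kallen}.

\begin{lemma}\label{L.eta}
There is a function $\eta(t)=O_0(\Gamma^{-1})$ such that
\[
\mathcal Q:=\sum_j\iota_j\int\Real\big(A_{0j}\overline{A_{1j}}\big)|\zeta_j|^2dx=\frac{h_q-\cH_{\times,q}}{w_0w_1}+O_J(\Gamma^{-N}).
\]
\end{lemma}
\begin{proof}
By the Leibniz rule and \eqref{phases}, the difference $\Real(A_{0j}\overline{A_{1j}})-a_j^2G_j^2$ is a sum of boundedly many terms
\[
c\,\Gamma^{-1}(\mathsf Da_j)(\mathsf D'a_j)\prod_if^{(i)}(\vartheta_{j_i}).
\]
Here $c$ is a bounded number independent of $\eta$, and $\mathsf D,\mathsf D'$ are monomials of degree at most $N$ in $\nu_0^{-1}Z_0$ and $\nu_1^{-1}Z_1$. By \eqref{telescope}, \eqref{nonstat} and \eqref{traces},
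\[
\mathcal Q=\eta\,\mathcal G+\Gamma^{-1}\mathcal B(\eta)+O_J(\Gamma^{-N}),
\]
where $\mathcal B(\eta)$ is the sum of the integrals $\int(\mathsf Da_j)(\mathsf D'a_j)|\zeta_j|^2dx$ with the coefficients $\iota_jc\prod_i\bar f^{(i)}$.

Let $\eta,\eta'$ be $O_0(1)$ and bounded by $1/2$. The formula for $a_j$ shows that $\mathcal B(\eta)=O_0(1)$, and that $\eta-\eta'=O_0(A)$ implies $\mathcal B(\eta)-\mathcal B(\eta')=O_0(A)$. Define $\eta_0:=0$ and
\[
\eta_{n+1}:=\mathcal G^{-1}\Big(\frac{h_q-\cH_{\times,q}}{w_0w_1}-\Gamma^{-1}\mathcal B(\eta_n)\Big).
\]
By \eqref{H3} and induction, $\eta_n=O_0(\Gamma^{-1})$ and $\eta_{n+1}-\eta_n=O_0(\Gamma^{-n-1})$ for $n\le N$. Take $\eta:=\eta_N$.
\end{proof}

\subsection{The diffeomorphism and the new fields}

Let $\phi^\rc,\Theta^\rc,W^\rc$ and $\phi^\rw,\Theta^\rw,W^\rw$ be the time-one maps, potentials and increments that Lemma \ref{L.push} associates with $\psi^\rc$ and $\psi^\rw$. In both cases the lemma is applied to the old pair $u$. Then
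\[
\hat u:=(\phi^\rc\circ\phi^\rw)[u]=u+\curl\hat\Theta,\qquad \hat\Theta:=\Theta^\rc+\phi^\rc_*\Theta^\rw.
\]

By Lemma \ref{L.momentum}, the vector $\int\hat\Theta_0\,dx$ is an obstruction to a symmetric, compactly supported stress. On $\RR^3$ it is half the angular momentum of the perturbation. We remove it with a third diffeomorphism.

Fix a Gevrey function $\varphi(x)$ of integral $1$ supported in $\Omega_0$. For $\sigma\in\RR^3$, let $\phi_\sigma$ be the time-one map of $\xi_\sigma:=\curl(\varphi\sigma)$. Given a curve $\sigma(t)$, set $\phi^\ra:=\phi_{\sigma(t)}$. The brackets $[Z_0,\xi_\sigma]$ and $[Z_1,\xi_\sigma]$ are the curls of $\varphi\dot\sigma+\xi_\sigma\times v$ and $\xi_\sigma\times B$. Hence $\phi^\ra[u]=u+W^\ra$ with $W^\ra=\curl\Theta^\ra$, where
\[
\Theta_0^\ra:=\int_0^1(\phi_{s\sigma})_*(\varphi\dot\sigma+\xi_\sigma\times v)\,ds,\qquad \Theta_1^\ra:=\int_0^1(\phi_{s\sigma})_*(\xi_\sigma\times B)\,ds,
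\]
and the integrands are pushed forward as potentials. In Lemma \ref{L.sigma} we choose $\sigma(t)$ so that
\begin{equation}\label{angular}
\int\big(\Theta_0^\ra+\phi^\ra_*\hat\Theta_0\big)\,dx=0\qquad\text{for all }t\in[0,T].
\end{equation}

Let $\Phi:=\phi^\ra\circ\phi^\rc$. We define the intermediate pair
\[
\tilde u:=\Phi[u]=u+\tilde W,\qquad \tilde W=\curl\tilde\Theta,\qquad \tilde\Theta:=\Theta^\ra+\phi^\ra_*\Theta^\rc,
\]
and the new pair
\[
u^{q+1}:=(\Phi\circ\phi^\rw)[u]=\tilde u+\Phi_*W^\rw=\phi^\ra[\hat u].
\]
Applying Lemma \ref{L.momentum} first to $u$ and then to $\tilde u$, we obtain $\cD(u^{q+1})+\nabla p=\Div S^{\mathrm{tot}}$, where
\begin{equation}\label{Stot}
S^{\mathrm{tot}}:=R+\cT_u(\tilde\Theta)+\cT_{\tilde u}(\Phi_*\Theta^\rw)+\sum_k(-1)^k\big(\tilde W_k\otimes\tilde W_k+\Phi_*(W_k^\rw\otimes W_k^\rw)\big).
\end{equation}
Since $\tilde\Theta+\Phi_*\Theta^\rw=\Theta^\ra+\phi^\ra_*\hat\Theta$, the same lemma and \eqref{angular} show that
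\begin{equation}\label{symint}
\int S^{\mathrm{tot}}dx\quad\text{is symmetric for all }t.
\end{equation}
The three diffeomorphisms are the identity outside $\Sigma$. All the potentials, increments and errors below are supported in $\Sigma$.

\section{Estimates on the diffeomorphism}\label{S.diffeo}

\begin{lemma}\label{L.flow}
Let $\xi=O_*(\epsilon/\lambda_*)$ be a spatial vector field supported in $\Sigma$, with $\epsilon\le1$. For $|s|\le1$, its flow satisfies $D\phi_s=\Id+O_*(\epsilon)$. If a function, field, potential or matrix is $O_*(A)$, then its push-forward by $\phi_s$ differs from it by $O_*(\epsilon A)$.
\end{lemma}
\begin{proof}
By Lemma \ref{L.charts}(iii), each trajectory in $\Sigma$ stays in one chart. In the coordinates $(\lambda_*y_1,\lambda_*y_2,\mu_1z,\mu_0t)$, the class $O_*$ is the usual Gevrey class, and the components of $\xi$ are $O_*(\epsilon)$. Lemmas \ref{L.ode} and \ref{L.calculus}(iii) show that composition with $\phi_s$ preserves $O_*$ bounds. The claims now follow from
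\[
f\circ\phi_s-f=\int_0^s(\xi\cdot\nabla f)\circ\phi_{s'}\,ds',\qquad \phi_s-x=\int_0^s\xi\circ\phi_{s'}\,ds'.\qedhere
\]
\end{proof}

The lemma applies to $\curl\psi^\rc$ with $\epsilon=\Xi^2(\lambda_*\ell)^2=\Xi^{-2}\eps_1^2$. By Lemma \ref{L.corrector},
\begin{equation}\label{estc}
\Theta_k^\rc=\cL_k\psi^\rc+O_*(\eps_1^2w_k\ell)=O_*(\Xi^2w_k\ell),\qquad W_k^\rc=O_*(\eps_1w_k).
\end{equation}
The differential of $\phi^\rw$ is large. However, this map is close to the identity in anisotropically rescaled coordinates.

\begin{lemma}\label{L.waves}
Let $\xi_j:=\curl(H_j\nabla z)$, regarded as a derivation. Then $\Theta_k^\rw=\sum_jF_{kj}\nabla z$, where $\supp F_{kj}\subset\supp(a_jG_j)$ and
\begin{equation}\label{Fkj}
F_{kj}=Z_kH_j-\tfrac12\xi_jZ_kH_j+\Oan(\eps_1^2w_k/\lambda_\sharp).
\end{equation}
The first two terms are $\Oan(w_k/\lambda_\sharp)$ and $\Oan(\eps_1w_k/\lambda_\sharp)$. In particular, $\Theta_k^\rw=\Of(w_k/\lambda_\sharp)$ and $W_k^\rw=\Of(w_k)$.
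\end{lemma}
\begin{proof}
The fields $\xi_j$ have disjoint supports, so each can be treated separately. By \eqref{curlz}, the flow $\phi_s$ of $\xi_j$ preserves $z$. Also $\cL_k(H_j\nabla z)=(Z_kH_j)\nabla z$, because $Z_kz$ is constant. Thus the first claim holds with
\[
F_{kj}:=\int_0^1(Z_kH_j)\circ\phi_{-s}\,ds.
\]
We have $H_j=\Oan(\ell/\lambda_\sharp)$. In the coordinates $(\lambda_\sharp y_1,\lambda_*y_2,\mu_1z,\mu_0t)$, the nonzero components of $\xi_j$ are $\lambda_\sharp\partial_{y_2}H_j$ and $-\lambda_*\partial_{y_1}H_j$. Both are $\Oan(\lambda_*\ell)$, hence $\Oan(\eps_1)$. Therefore $\xi_j$ gains a factor $\eps_1$ in the class $\Oan$, and by Lemma \ref{L.ode} composition with $\phi_s$ preserves this class. Taylor's formula in $s$ gives \eqref{Fkj}.
\end{proof}

\begin{lemma}\label{L.moments}
For every vector field $Y=O_0(A)$, one has $\int Y\cdot\hat\Theta_k\,dx=O_*(\eps_3w_k\ell A)$.
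\end{lemma}
\begin{proof}
By \eqref{estc}, \eqref{nonstat} and \eqref{par2}, the contribution of $\Theta_k^\rc$ is $O_*(\eps_1^2w_k\ell A)$. The other contribution is $\sum_j\int(Y'\cdot\nabla z)F_{kj}\,dx$, where $Y':=(\phi^\rc)^{-1}_*Y=O_*(A)$. In the part coming from $Z_kH_j$, we use \eqref{ZH} and integrate by parts once in $y_1$. This gains a factor $\lambda_*/\lambda_\sharp\le\eps_1$. The other terms of \eqref{Fkj} already carry a factor $\eps_1$. Since $w_k/\lambda_\sharp=\eps_2w_k\ell$, this contribution is $O_*(\eps_1\eps_2w_k\ell A)$.
\end{proof}

\begin{lemma}\label{L.sigma}
There is a curve $\sigma(t)$ satisfying \eqref{angular} such that $\sigma$ and $\dot\sigma$ are $O_*(\eps_3w_0\ell)$.
\end{lemma}
\begin{proof}
The matrices $K_\sigma:=D\phi_\sigma^{-\top}$ and $\bar K_\sigma:=\int_0^1K_{s\sigma}\,ds$ are Gevrey functions of $(x,\sigma)$ for $|\sigma|\le1$, and they equal $\Id$ at $\sigma=0$. After a change of variables, \eqref{angular} reads
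\[
\Big(\int\varphi\bar K_\sigma\,dx\Big)\dot\sigma+\int\bar K_\sigma(\xi_\sigma\times v)\,dx+\int K_\sigma\hat\Theta_0\,dx=0.
\]
The first matrix has a bounded inverse when $|\sigma|$ is below a constant $c$. Write $\sigma=\eps_3w_0\ell\,\bar\sigma$, so that the equation becomes $\frac d{dt}\bar\sigma=\mathcal F(\bar\sigma,t)$. The field $\xi_\sigma$ is linear in $\sigma$, and Lemma \ref{L.moments} applies to the rows of $\partial_\sigma^nK_\sigma$ with $A=C^nn!^2$. It follows that $|\mathcal F|\le C(1+|\bar\sigma|)$ while $|\sigma|\le c$, and that for bounded $\bar\sigma$ the function $\mathcal F$ is $O(1)$ for the frame $\{\partial_{\bar\sigma_i},\mu_0^{-1}\partial_t\}$.

By Gr\"onwall's inequality, the solution with $\bar\sigma(0)=0$ exists on $[0,T]$ and is bounded by a constant. Lemma \ref{L.calculus}(ii), applied to the field $\mu_0^{-1}(\partial_t+\mathcal F\cdot\nabla_{\bar\sigma})$, shows that $\bar\sigma(t)$ and $\mathcal F(\bar\sigma(t),t)$ are $O_*(1)$.
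\end{proof}

Thus $\xi_{\sigma(t)}=O_*(\eps_3w_0\ell)$. Since $w_0=\mu_0\ell\le\lambda_*\ell$, Lemma \ref{L.flow} applies to this field too with $\epsilon=\Xi^{-2}\eps_1^2$. It gives $\Theta_k^\ra=O_*(\eps_3w_0\ell)$. The first formula for $W_k$ in Lemma \ref{L.push} gives $W_k^\ra=O_*(\mu_k\eps_3w_0\ell)=O_*(\eps_1w_k)$. Combining this with \eqref{estc}, we conclude that
\begin{gather}
(D\Phi)^{\pm1}=\Id+O_*(\eps_1^2),\qquad \Phi_*S=S+O_*(\eps_1^2A)\ \text{ if }S=O_*(A),\label{estPhi}\\
\tilde W_k=O_*(\eps_1w_k),\qquad \tilde\Theta_k=\cL_k\psi^\rc+O_*(\eps_3w_d\ell).\label{esttilde}
\end{gather}

\section{Estimates on the vector fields}\label{S.fields}

Let $\tilde Z_k$ and $Z_k^{q+1}$ be the derivatives associated with $\tilde u$ and $u^{q+1}$. We denote by $O_\sharp$ the class of the frame
\[
\cX_\sharp:=\{\lambda_\sharp^{-1}\partial_{x_i},\ (\lambda_\sharp w_k)^{-1}Z_k^{q+1}\}=\Gamma\,\cX_{q+1}.
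\]
Since $\Gamma$ exceeds any constant, $f=O_\sharp(A)$ implies $\|f\|_{q+1}\le CA$. This is why the Gevrey constants do not accumulate.

\begin{lemma}\label{L.sharp}
If $f=O_*(A)$, then $f=O_\sharp(A)$. If $f=\Of(A)$, then $f\circ\Phi^{-1}=O_\sharp(A)$. Moreover,
\begin{equation}\label{newfields}
u_k^{q+1}-u_k=O_\sharp(w_k),\qquad u_k^{q+1}=O_\sharp(1),\qquad \nabla u_k^{q+1}=O_\sharp(\lambda_\sharp w_k).
\end{equation}
\end{lemma}
\begin{proof}
We first prove the two implications for the frame $\tilde\cX:=\{\lambda_\sharp^{-1}\partial_{x_i},(\lambda_\sharp w_k)^{-1}\tilde Z_k\}$. The first follows from \eqref{esttilde} and
\[
(\lambda_\sharp w_k)^{-1}\tilde Z_k=\eps_2\,\mu_k^{-1}Z_k+(\tilde W_k/w_k)\cdot\lambda_\sharp^{-1}\nabla.
\]
For the second, the pull-back of $\tilde\cX$ by $\Phi$ consists of the fields $\eps_2\mu_k^{-1}Z_k$ and the columns of $\lambda_\sharp^{-1}(D\Phi)^{-1}$. By \eqref{estPhi}, these are $\Of(1)$-combinations of the fields that define $\Of$.

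In particular, $u_k^{q+1}-\tilde u_k=\Phi_*W_k^\rw=O_{\tilde\cX}(w_k)$. So $\cX_\sharp$ consists of $O_{\tilde\cX}(1)$-combinations of fields of $\tilde\cX$, and $O_{\tilde\cX}\subset O_\sharp$. This proves the implications and the first bound in \eqref{newfields}. The other two follow from \eqref{H1} and $\omega_k\le\mu_k\le\lambda_\sharp w_k$.
\end{proof}

\begin{lemma}\label{L.products}
There are functions $g_{klj}=\Oan(w_kw_l/\lambda_\sharp)$, supported in $\supp(a_jG_j)$, such that
\[
W_k^\rw\otimes W_l^\rw=\sum_j\Big(\ell^2\mu_{kj}\mu_{lj}\Real\big(A_{kj}\overline{A_{lj}}\big)+\partial_{y_1}g_{klj}\Big)\zeta_j\otimes\zeta_j+\Of(\eps_3w_kw_l).
\]
\end{lemma}
\begin{proof}
The supports are disjoint, so we fix $j$. By \eqref{curlz}, \eqref{ZH}, \eqref{Fkj} and $\lambda_*/\lambda_\sharp\le\eps_1\eps_2$,
\[
\curl(F_{kj}\nabla z)=(V_k+V_k')\,\zeta_j+\Oan(\eps_3w_k),
\]
where
\[
V_k:=\sqrt2\,\ell\mu_{kj}\Real\big(A_{kj}e^{\ii\theta_j}\big),\qquad V_k':=\tfrac12\partial_{y_1}\xi_jZ_kH_j.
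\]
The term $V_k'$ is quadratic in $H_j$. It is therefore a combination of $1$ and $e^{\pm2\ii\theta_j}$, with coefficients $O_*(\eps_1w_k)$. So $V_kV_l'$ and $V_k'V_l$ contain only odd harmonics, while $V_k'V_l'=\Oan(\eps_1^2w_kw_l)$. Hence
\[
(V_k+V_k')(V_l+V_l')=\ell^2\mu_{kj}\mu_{lj}\Real\big(A_{kj}\overline{A_{lj}}\big)+\sum_{1\le|n|\le3}c_ne^{\ii n\theta_j}+\Oan(\eps_1^2w_kw_l),
\]
with $c_n=O_*(w_kw_l)$. Put $g_{klj}:=\sum_nc_ne^{\ii n\theta_j}/(\ii n\lambda_\sharp)$. Then $\partial_{y_1}g_{klj}$ differs from the middle sum by $\Oan(w_kw_l\lambda_*/\lambda_\sharp)$.
\end{proof}

\begin{lemma}\label{L.energy}
The new energy and cross helicity satisfy
\[
\cE_{q+1}=e_q-\delta_{q+1}+O_*\big((\eps_1^2+\eps_2)\delta\big),\qquad \cH_{\times,q+1}=h_q+O_*(\eps_3w_0w_1).
\]
\end{lemma}
\begin{proof}
We first discard $\phi^\ra$. We have $\hat u_k\circ\phi^\rc=(u_k+W_k^\rc)\circ\phi^\rc+D\phi^\rc\,W_k^\rw=\Of(1)$. By Lemma \ref{L.sigma}, $D\phi^\ra-\Id$ and $\partial_t\phi^\ra$ are $O_*(\eps_3w_0\ell)$. Since $u^{q+1}=\phi^\ra[\hat u]$, we get
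\[
u_k^{q+1}\circ\Phi=\hat u_k\circ\phi^\rc+\Of(\eps_3w_0\ell).
\]
The maps preserve volume, and $w_0\ell\le w_0w_1\le\delta$. So it suffices to prove the lemma for $\hat u$.

Expand $\int\hat u_k\cdot\hat u_l\,dx$ using $\hat u-u=\curl\hat\Theta=W^\rc+\phi^\rc_*W^\rw$. By Lemma \ref{L.moments} and $\omega_l\ell\le w_l$,
\[
\int u_l\cdot\curl\hat\Theta_k\,dx=\int\curl u_l\cdot\hat\Theta_k\,dx=O_*(\eps_3w_kw_l).
\]
By \eqref{estc}, we have $\int W_k^\rc\cdot W_l^\rc\,dx=O_*(\eps_1^2w_kw_l)$ and
\[
\int W_k^\rc\cdot\phi^\rc_*W_l^\rw\,dx=\int\big((\phi^\rc)^{-1}_*\curl W_k^\rc\big)\cdot\Theta_l^\rw\,dx=O_*(w_kw_l\lambda_*/\lambda_\sharp).
\]
The remaining term is $\int(D\phi^\rc W_k^\rw)\cdot(D\phi^\rc W_l^\rw)\,dx$, where $D\phi^\rc=\Id+O_*(\eps_1^2)$. We insert Lemma \ref{L.products} and move $\partial_{y_1}$ from $g_{klj}$ onto $|\zeta_j|^2$. Altogether,
\[
\int(\hat u_k\cdot\hat u_l-u_k\cdot u_l)\,dx=\sum_j\ell^2\mu_{kj}\mu_{lj}\int\Real\big(A_{kj}\overline{A_{lj}}\big)|\zeta_j|^2dx+O_*(\eps_3w_kw_l).
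\]
For $k=l=d$, the sum is $\delta\mathcal G+O_*(\Gamma^{-N}\delta)$, by \eqref{Akj}, \eqref{telescope}, \eqref{nonstat} and \eqref{traces}. For $k=l=d'$, it is $O_*(w_{d'}^2)=O_*(\eps_2\delta)$. For $k\ne l$, it is $w_0w_1\mathcal Q$. The definition of $\mathcal G$ and Lemma \ref{L.eta} finish the proof.
\end{proof}

\section{Estimates on the Reynolds stress}\label{S.stress}

\begin{lemma}\label{L.stress}
Let $p':=(-1)^d\delta\rho\chi^2+p^\rc$. Then $S^{\mathrm{tot}}\equiv p'\Id+S^{\mathrm{err}}$, where $S^{\mathrm{err}}=O_\sharp\big((\eps_1^2+\eps_2)\delta\big)$ is supported in $\Sigma$.
\end{lemma}
\begin{proof}
We go through the terms of \eqref{Stot}, using Lemma \ref{L.sharp} to pass to the class $O_\sharp$.

\emph{Small quadratic terms.} By \eqref{esttilde}, $\tilde W_k\otimes\tilde W_k=O_*(\eps_1^2\delta)$. By Lemma \ref{L.waves} and \eqref{par1}, $\Phi_*(W_{d'}^\rw\otimes W_{d'}^\rw)=O_\sharp(\eps_2\delta)$.

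\emph{Terms linear in the waves.} Since $\tilde Z_k=\Phi_*Z_k$,
\[
\tilde Z_k(\Phi_*\Theta_k^\rw)=\big(Z_k(D\Phi^{-\top}\Theta_k^\rw)\big)\circ\Phi^{-1}=O_\sharp(\mu_kw_k/\lambda_\sharp).
\]
Also $\nabla\tilde u_k=O_*(\omega_k+\lambda_*\eps_1w_k)=O_*(\mu_k)$. As $\mu_kw_k/\lambda_\sharp=\eps_2w_k^2$, formula \eqref{defT} gives $\cT_{\tilde u}(\Phi_*\Theta^\rw)=O_\sharp(\eps_2\delta)$.

\emph{The main quadratic term.} We use Lemma \ref{L.products} with $k=l=d$. Let $g_j:=g_{ddj}$, and let $\zeta'=O_*(1)$ be the $i$th component of $D\Phi\,\zeta_j$. The $i$th row of $\Phi_*\big((\partial_{y_1}g_j)\,\zeta_j\otimes\zeta_j\big)$ is the push-forward of the vector field
\[
\zeta'(\partial_{y_1}g_j)\,\zeta_j=-\curl(g_j\zeta'\nabla z)+\partial_{y_2}(g_j\zeta')\,\partial_{y_1}-g_j(\partial_{y_1}\zeta')\,\zeta_j,
\]
where we used \eqref{curlz}. The push-forward of a curl is a curl, and the last two terms are $\Oan(\delta\lambda_*/\lambda_\sharp)$. By \eqref{Akj} and \eqref{estPhi}, it follows that
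\[
\Phi_*(W_d^\rw\otimes W_d^\rw)\equiv\delta\sum_ja_j^2G_j^2\,\zeta_j\otimes\zeta_j+O_\sharp(\eps_3\delta).
\]
In view of \eqref{decomp}, this means that
\[
R+(-1)^d\Phi_*(W_d^\rw\otimes W_d^\rw)\equiv(-1)^d\delta\rho\chi^2\Id+S^{\mathrm{osc}}+O_\sharp(\eps_3\delta).
\]

\emph{The corrector.} By \eqref{esttilde} and $\mu_kw_d\ell\le\delta$, we have $\cT_u(\tilde\Theta)=\cT_u(\cL\psi^\rc)+O_*(\eps_3\delta)$. Lemma \ref{L.corrector} then gives $S^{\mathrm{osc}}+\cT_u(\tilde\Theta)\equiv p^\rc\Id+O_*(\eps_3\delta)$.

Adding these contributions proves the lemma, since $\eps_3\le\eps_1^2+\eps_2$.
\end{proof}

\section{Final correction and conclusion}\label{S.final}

It remains to make the error symmetric. Write $S^{\mathrm{err}}=S^{\mathrm{sym}}+\mathsf A(E)$, with $S^{\mathrm{sym}}$ symmetric. By \eqref{symint} and Lemma \ref{L.stress}, $\int E\,dx=0$ for all $t$. Thanks to \eqref{newfields}, we can apply Lemma \ref{L.div} to each component of $E$, with the frame $\cX_\sharp$ and with $\Omega$ equal to the closed $r$-neighborhood of $\Omega_q$. Since $\log\lambda_\sharp\le2/r$, we obtain vector fields $F_1,F_2,F_3$, supported in $\Omega_{q+1}\times[0,T]$, such that
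\[
E=\sum_i\partial_{x_i}F_i,\qquad \nabla F_i=O_\sharp\big(r^{-4}(\eps_1^2+\eps_2)\delta\big).
\]
Let $\mathsf N$ be the matrix whose $i$th column is $\curl F_i$. Then $\Div\mathsf N=\curl E=\Div\mathsf A(E)$ and $\Div\mathsf N^\top=0$. Hence
\[
R_{q+1}:=S^{\mathrm{sym}}+\mathsf N+\mathsf N^\top,\qquad p_{q+1}:=p-p'
\]
complete $u^{q+1}$ to a subsolution.

We check the inductive hypotheses. Note that $\Gamma_{q+1}=\Gamma^b\le\Gamma^2$ and $Cr^{-4}=C(\log\lambda)^4\le\Gamma$. By \eqref{par3},
\[
\|R_{q+1}\|_{q+1}\le Cr^{-4}\Gamma^{-4}\delta_{q+1}\le\delta_{q+1}/\Gamma_{q+1},
\]
which is \eqref{H2}. In the same way, \eqref{H3} follows from Lemma \ref{L.energy}, \eqref{par3} and \eqref{targets}.

By \eqref{newfields}, $\|\nabla u_k^{q+1}\|_{q+1}\le C\lambda_\sharp w_k\le\omega_{k,q+1}$. The derivatives of $u_k^{q+1}$ of order $n\ge1$ along $\cX_{q+1}$ are bounded by $C^{n+1}\Gamma^{-n}n!^2\le n!^2$, and $|u_k^{q+1}-u_k|\le Cw_k\le2^{-q-1}/M$. This proves \eqref{H1}. Finally, \eqref{increments} follows from \eqref{newfields}, from the identity $\partial_t=Z_0^{q+1}-v_{q+1}\cdot\nabla$ and from $|p'|\le C\delta$.

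For a static subsolution and $d=1$, we carry out the same construction without the variable $t$. Thus $Z_0$ is removed from all frames, the charts are $(y_1,y_2,z)$, and the term $\mu_0t$ is removed from $\theta_j$. We take $\rho:=1$, $\eta:=0$ and $\sigma:=0$, and omit Lemmas \ref{L.eta}, \ref{L.sigma} and \ref{L.energy}. Hypothesis \eqref{H3} is then not used. Because $d=1$, the phases $\vartheta_j$ do not involve $t$, so the diffeomorphisms do not depend on time. All potentials and increments with $k=0$ vanish, and \eqref{angular} holds trivially. The other estimates are unchanged, and the new subsolution is static. This completes the proof of Proposition \ref{P.step}.\qed

\section{Proofs of the main results}\label{S.proofs}

If $\alpha,\beta$ satisfy \eqref{range}, we take $d=0$ when $\alpha\le\beta$ and $d=1$ otherwise. In both cases we can choose $\gamma_0>\alpha$, $\gamma_1>\beta$ and $\kappa$ as in \eqref{exponents}.

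Suppose that a subsolution satisfies the inductive hypotheses with $q=0$, and iterate Proposition \ref{P.step}. By \eqref{increments} and interpolation,
\begin{equation}\label{convergence}
\sum_{q\ge0}\|u_k^{q+1}-u_k^q\|_{C^\gamma}\le C\sum_{q\ge0}\lambda_{q+1}^{\gamma-\gamma_k}\qquad(0<\gamma<\gamma_k),
\end{equation}
and the right-hand side tends to $0$ as $a\to\infty$. The pressures converge uniformly, and $R_q\to0$. The limit is therefore a weak solution in $U$ with the required regularity. The fields and the pressure agree with the initial ones outside a compact subset of $U$. The means of the fields are unchanged because the increments are curls. The helicity is unchanged because $\int\phi_*A\cdot\phi_*B\,dx=\int A\cdot B\,dx$. When \eqref{H3} is in force, the energy and the cross helicity in $U$ are $\lim e_q$ and $\lim h_q$. It remains to choose the initial subsolutions.

\subsection{Proof of Theorem \ref{T.torus}}

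Take $U=\Omega_0=\TT^3$, and assume that $2b\gamma_d+\tau<1-\kappa$. Extend $e,h$ to functions in $C_c^\infty(\RR)$, and let $e_q,h_q$ be their smooth Fourier truncations to frequencies at most $\omega_{0,q}^{1/2}$. They converge to $e,h$ in each $C^n$ faster than any power of $\lambda_q^{-1}$. Bernstein's inequality then gives \eqref{targets} for large $a$.

Let $V:=(2\pi)^3$ and $\bar e:=e_0-\delta_0$. For a small $\epsilon>0$ and a large integer $m$, define $g_1(t)$, $g_2(t)$ and $g_3(t)>0$ by
\[
g_1:=\Big(\frac{2\bar e}V\Big)^{1/2},\qquad g_2:=\frac{4h_0}{Vg_1},\qquad \frac V2g_3^2:=\frac{\bar e}2-\frac{2h_0^2}{\bar e}-V\epsilon^2-\frac{V(g_1')^2}{2m^2\epsilon^2}.
\]
Since $e>2|h|$, we can fix $\epsilon$ and then $m$, independently of the large parameter $a$, so that $g_3$ is bounded below. Put $L:=\lceil\lambda_0^{1-\kappa}\rceil$ and
\[
F:=\frac{g_1}{m\epsilon}\cos\theta+\cos(Lx_3)\int_0^tg_3,\qquad \theta:=Lx_3+mx_2+m\epsilon\sin x_3\int_0^t\frac{g_2}{g_1}.
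\]
The field $B^\circ:=\epsilon(\cos x_3,\sin x_3,0)$ satisfies $\curl B^\circ=-B^\circ$, so its helicity is $-V\epsilon^2\ne0$. Let $(v_0,B_0)$ be the image of $(0,B^\circ)$ under the shear $x\mapsto x+F\be_1$, where $\be_1,\be_2,\be_3$ is the Cartesian basis:
\[
v_0=\Big(\frac{g_1'}{m\epsilon}\cos\theta-g_2\sin x_3\sin\theta+g_3\cos(Lx_3)\Big)\be_1,\qquad B_0=B^\circ-g_1\sin x_3\sin\theta\;\be_1.
\]
These fields have zero mean. Integrating first in $x_2$, we find
\[
\cE_0=V\Big(\epsilon^2+\frac{g_1^2+g_2^2}4+\frac{(g_1')^2}{2m^2\epsilon^2}+\frac{g_3^2}2\Big)=\bar e,\qquad \cH_{\times,0}=\frac{Vg_1g_2}4=h_0.
\]
So \eqref{H3} holds. Moreover, $|B_0|\ge\max\{\epsilon|\sin x_3|,\ \epsilon-g_1|\sin x_3|\}$ is bounded below independently of $a$.

On functions independent of $x_1$, we have $Z_0=\partial_t$ and $Z_1=\epsilon\sin x_3\,\partial_{x_2}$. Hence
\[
\cD(u^0)=(Z_0^2-Z_1^2)F\;\be_1=\Real\big((Ae^{\ii mx_2}+g_3')\,e^{\ii Lx_3}\big)\be_1
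\]
for a function $A(x_3,t)$ that does not involve $L$. Thus $\cD(u^0)=\Div R_0$, where $R_0$ is the symmetric matrix whose only nonzero entries are
\[
(R_0)_{13}=(R_0)_{31}:=\Real\frac{(Ae^{\ii mx_2}+g_3')\,e^{\ii Lx_3}}{\ii L},\qquad (R_0)_{12}=(R_0)_{21}:=\Real\frac{(\partial_{x_3}A)\,e^{\ii mx_2+\ii Lx_3}}{mL}.
\]
We take $p_0:=0$.

Consider the frame $\mathcal Y:=\{\partial_{x_2},L^{-1}\partial_{x_3},\omega_{0,0}^{-1/2}\partial_t\}$. By Bernstein's inequality, $e_0$, $h_0$ and their first two derivatives are $O_{\mathcal Y}(1)$. Therefore
\[
u_k^0=O_{\mathcal Y}(1),\qquad \nabla u_k^0=O_{\mathcal Y}(L),\qquad R_0=O_{\mathcal Y}(1/L).
\]
On these functions, each field of $\cX_0$ acts as an $O_{\mathcal Y}(1)$-multiple of a field of $\mathcal Y$, times a number that tends to $0$ as $a\to\infty$. In addition, $L/\omega_{k,0}\to0$ because $\kappa>\gamma_k$, and $\Gamma_0/(L\delta_0)\to0$ by the choice of $\tau$. So \eqref{H1} and \eqref{H2} hold for large $a$, with $M$ depending only on $e$ and $h$. The iteration yields the desired solution, whose magnetic field satisfies $|B|\ge1/M$.\qed

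\subsection{Proof of Theorem \ref{T.compact}}

We may assume that $\bar B_0\ne0$, after replacing it by a small nonzero field if necessary. Convolving it with a Gevrey bump, we obtain a nonzero, compactly supported, divergence-free Gevrey field $B^*$ with $\|B^*-\bar B_0\|_{C^\beta}<\eps/2$. If $\bar B_0$ has nonzero helicity, we can also arrange that $B^*$ has the same helicity, by multiplying it by a number close to $1$.

The pair $v_0=B_0:=B^*$ solves \eqref{MHD} with zero pressure. Let $U$ be a ball on whose closure $B^*$ does not vanish, and let $\Omega_0\subset U$ be a closed ball. Then \eqref{H1} and \eqref{H2} hold with $R_0=0$, for some $M$ and all large $a$. Fix $a$ so large that, in addition, the sum in \eqref{convergence} with $k=1$ and $\gamma=\beta$ is less than $\eps/2$. For all $q$, take
\[
e_q(t):=2\int_U|B^*|^2dx+\delta_0-4\epsilon t,\qquad h_q(t):=\int_U|B^*|^2dx-\epsilon t,
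\]
with $\epsilon>0$ so small that \eqref{H3} holds. Extend the limit by $(B^*,B^*)$ outside $U$. The result is a weak solution on $\RR^3$ with $\cE'=-4\epsilon$ and $\cH_\times'=-\epsilon$, and it has all the stated properties.\qed

\subsection{Proof of Theorem \ref{T.smooth}}

By the symmetry $u(x,t)\mapsto s\,u(x,st)$, we may take $T=1$. Let $\varphi\ge0$ be a Gevrey function on $\TT$ of integral $1$, supported in $(-\frac12,\frac12)$. Let $f$ be a Gevrey function on $\TT$ of zero mean, equal to $1$ on $[-1,1]$ and to $0$ near $\pi$. Define
\[
w(x_1,t):=-\frac12\int_{x_1-t}^{x_1+t}\varphi(s-\pi)\,ds,\qquad g(x_1,t):=\int_{-1}^{x_1}\big(\varphi(s)-\varphi(s-\pi)\big)\,ds+\int_0^t\partial_{x_1}w\,dt'.
\]
These periodic functions solve
\[
\partial_tg=\partial_{x_1}w,\qquad \partial_tw=\partial_{x_1}g-\varphi.
\]
For $|x_1|\le1$ and $0\le t\le1$, we have $w=0$ and $g=\int_{-1}^{x_1}\varphi$. Consequently,
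\begin{equation}\label{flux}
\frac d{dt}\int_\TT wg\,dx_1=-\int_\TT\varphi g\,dx_1=-\frac12.
\end{equation}
For $0<\epsilon\le1$, put
\begin{gather*}
\bar v:=\epsilon\,w\,\varphi'(x_2)\,\be_3,\qquad \bar B:=f(x_2)\,\be_1+\epsilon\,g\,\varphi'(x_2)\,\be_3,\\
\bar R:=-\epsilon\,\varphi(x_1)\varphi(x_2)\,(\be_2\otimes\be_3+\be_3\otimes\be_2).
\end{gather*}
Since $f\varphi'=\varphi'$, the tuple $(\bar v,\bar B,0,\bar R)$ is a subsolution on $\TT^3\times[0,1]$, and its fields have zero mean.

This subsolution is static on $U:=(-1,1)^2\times\TT$, where $|\bar B|\ge1$. Its stress is supported in $\Omega_0:=\{x_1^2+x_2^2\le9/16\}\subset U$. Take $d=1$, $\beta<\gamma_1<1/3$, and any $\gamma_0,\kappa$ satisfying \eqref{exponents}. We can choose $M$ and $a$ so that \eqref{H1} holds for all $\epsilon\le1$, and then $\epsilon$ so that \eqref{H2} holds. The static iteration produces a time-independent, divergence-free field $B\in C^\beta$ on $U$ with $\Div(B\otimes B)=\nabla p$. Both $B-\bar B$ and $p$ are compactly supported in $U$.

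Extend $B$ by $\bar B$ and $p$ by $0$. Because $\bar v=0$ on $U$, the pair $(\bar v,B)$ is a weak solution on $\TT^3\times[0,1]$. Its cross helicity is $\int\bar v\cdot\bar B\,dx$, which is strictly decreasing by \eqref{flux}.

Finally, let $Y$ be a smooth divergence-free field with nonzero helicity, supported in a ball near the plane $x_2=\pi$ on which $\bar v=B=0$. For every $s\in\RR$, the pair $(\bar v+sY,B+sY)$ is a weak solution, and its cross helicity differs from the previous one by a constant. Its magnetic helicity is a polynomial of degree two in $s$, so it is nonzero for large $s$. The energy is constant by \eqref{rigE}, since the velocity is smooth.\qed

\subsection{Proof of Corollary \ref{C.sharp}}

Part (ii) follows from Theorem \ref{T.torus} if $2\alpha+\beta<1$, and from Theorem \ref{T.smooth} if $\beta<1/3$. Part (i) follows from Theorem \ref{T.torus} if $\alpha+2\beta<1$.

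Suppose now that $\alpha<1/3$. We use \cite[Theorem 1.1]{EPPext}, applied to the zero solution on a small ball. It provides a weak Euler flow $v^E\in C^\alpha(\RR^3\times[0,T])$, supported in the unit ball, with any prescribed smooth energy profile above a certain constant. We choose a strictly decreasing profile. Near that ball, every periodic divergence-free test field agrees with a compactly supported one, so $v^E$ is also a weak Euler flow on $\TT^3$. Let $Y$ be a smooth divergence-free field with nonzero helicity, supported in a disjoint ball. Then $(v^E+Y,Y)$ is the required solution.\qed

\appendix

\section{Gevrey estimates}

The next two lemmas are instances of the classical method of majorants. Their estimates are pointwise, so they may be used on any subset of the domain. The constants in the conclusions depend only on those in the hypotheses and on the numbers of fields and components.

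\begin{lemma}\label{L.calculus}
Fix a frame $\cX$ and write $O=O_\cX$.
\begin{enumerate}
\item If $f=O(A)$ and $g=O(A')$, then $fg=O(AA')$, and $Xf=O(A)$ for all $X\in\cX$.
\item Let $P_1,P_2,\dots$ belong to a finite family of operators $c_0+\sum_{X\in\cX}c_XX$, whose scalar or matrix coefficients are $O(1)$. If $f=O(A)$, then $|P_1\cdots P_nf|\le C^{n+1}n!^2A$.
\item Let $g$ be a vector-valued function with $Xg=O(1)$ for all $X\in\cX$. If $|D^nF|\le C^{n+1}n!^2A$ on the range of $g$ for all $n\ge0$, then $F\circ g=O(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the Leibniz rule and from $n!\,n'!\le(n+n')!\le2^{n+n'}n!\,n'!$.

For (ii), expand $P_1\cdots P_nf$. Each term is a product of derivatives of $f$ and of $n$ coefficients, of orders $i_0,\dots,i_n$ with sum at most $n$. It is thus bounded by $C^{n+1}A\,n!\,i_0!\cdots i_n!$. Since the $i$th derivative of $(1-s)^{-1}$ at $0$ is $i!$, the sum of $i_0!\cdots i_n!$ over all terms is at most $C^n$ times
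\[
\Big(\frac1{1-s}\Big(1+\frac d{ds}\Big)\Big)^n\frac1{1-s}\bigg|_{s=0}\le\Big(\frac2{1-s}\frac d{ds}\Big)^n\frac1{1-s}\bigg|_{s=0}=2^n(2n-1)!!\le4^nn!.
\]

For (iii), introduce new variables $Y$ and add their partial derivatives to the frame. The derivatives of $F\circ g$ are obtained by applying the operators $X+(Xg)\cdot\nabla_Y$ to $F(Y)$ and then setting $Y=g$. So (ii) applies.
\end{proof}

\begin{lemma}\label{L.ode}
Suppose that $\partial_sY=F(Y,s)$ for $|s|\le1$, and that $|D_Y^nF|\le C^nn!^2$ along the trajectory for all $n\ge1$. Then the derivatives of $Y(s)$ of order $n\ge1$ with respect to $Y(0)$ are bounded by $(C')^nn!^2$.
\end{lemma}
Parameters are covered by adding trivial equations for them.
\begin{proof}
Fix $n$, and assume that $s\ge0$. Only the derivatives of $F$ of order $1\le i\le n$ matter, and they are bounded by $C^ii!\,n^{i-1}$. By the Fa\`a di Bruno formula and Gr\"onwall's inequality, the derivatives of $Y$ up to order $n$ are dominated by the corresponding derivatives at $y_0=0$ of the solution of
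\[
\partial_sy=\frac{Cy}{1-Cny},\qquad y(0)=y_0.
\]
For $0\le s\le1$, this solution is holomorphic and bounded in a disk $|y_0|\le c/n$, with $c$ and the bound independent of $n$. Cauchy's inequality bounds its $n$th derivative by a constant times $n!\,(n/c)^n$, which is at most $(C')^nn!^2$.
\end{proof}

\section{The divergence equation}

The following variant of Bogovski\u{\i}'s construction \cite{Bog} keeps track of the derivatives along $Z_0$ and $Z_1$.

\begin{lemma}\label{L.div}
Let $0<r<1/2$, and let $\Omega$ be a closed metric neighborhood of $\Omega_0$ whose closed $2r$-neighborhood lies in $U$. Let $u$ be a pair of divergence-free fields, and let $\cX=\{L^{-1}\partial_{x_i},L_k^{-1}Z_k\}$ with $L,L_0,L_1\ge1/r$. Assume that $u_k=O_\cX(1)$ and $\nabla u_k=O_\cX(L_k)$.

If $f=O_\cX(A)$ is supported in $\Omega\times[0,T]$ and has zero spatial mean at all times, then $f=\Div F$ for a smooth field $F$ that is spatially supported in the closed $2r$-neighborhood of $\Omega$ and satisfies
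\[
\nabla F=O_\cX\big((\log L+r^{-4})A\big).
\]
If $f$ does not depend on $t$, neither does $F$.
\end{lemma}
\begin{proof}
For a Gevrey kernel $K$ supported in the ball of radius $2$, write $K_s:=s^{-3}K(\cdot/s)$. We claim that
\begin{equation}\label{conv}
f*K_s=O_\cX(A)\qquad\text{uniformly in }0<s\le r.
\end{equation}
Let $\hat X$ denote the field $X\in\cX$ acting on two spatial variables $x,x'$ at once. For instance, $\hat Z_0=\partial_t+v(x)\cdot\nabla_x+v(x')\cdot\nabla_{x'}$. Since the fields are divergence-free,
\[
X_1\cdots X_n(f*K_s)(x)=s^{-3}\int\hat X_1\cdots\hat X_n\Big(f(x')\,K\Big(\frac{x-x'}s\Big)\Big)dx'.
\]
By Lemma \ref{L.calculus}, it suffices to show that $\hat X(x-x')/s$ is $O(1)$ for the lifted frame, on the set where $x'\in\Omega$ and $|x-x'|\le2s$. This function is either $0$ or $(u_k(x)-u_k(x'))/(sL_k)$. By the mean value theorem, its derivatives of order $n$ are bounded by $2L_k^{-1}\sup|\nabla X_1\cdots X_nu_k|$. We have $\nabla X=(X+c_X)\nabla$ with a matrix $c_X=O_\cX(1)$, so Lemma \ref{L.calculus}(ii) bounds this quantity by $C^{n+1}n!^2$. This proves \eqref{conv}.

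Let $\varphi$ be a Gevrey function of integral $1$ supported in the unit ball, and put $K:=x\,(\varphi*\varphi)$. Then $\partial_s(\varphi*\varphi)_s=-\Div K_s$, so
\[
f-f*\varphi_r*\varphi_r=\Div F',\qquad F':=\int_0^rf*K_s\,ds.
\]
Placing the gradient on either factor, we get $\nabla(f*K_s)=O_\cX(A\min\{L,1/s\})$ from \eqref{conv}. Hence $\nabla F'=O_\cX(A\log L)$.

The function $g:=f*\varphi_r$ has zero mean and is supported in the closed $r$-neighborhood $\Omega'$ of $\Omega$. Fix $x_0\in\Omega_0$. Join it to each $x'\in\Omega'$ by a path $c_{x'}:[0,1]\to\Omega'$ that depends measurably on $x'$ and has length bounded in terms of $\Omega_0$ and $U$. Then $g*\varphi_r=\Div F''$, where
\[
F''(x,t):=-\int g(x',t)\int_0^1\varphi_r\big(x-c_{x'}(s)\big)\,\dot c_{x'}(s)\,ds\,dx'.
\]
Since $X(x/r)$ and $X(L_0t)$ are $O_\cX(1)$ for all $X\in\cX$, Gevrey functions of $(x/r,L_0t)$ are $O_\cX(1)$. In particular,
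\[
|\partial_t^ng(x',t)|=\Big|\int Z_0^n\big(f\,\varphi_r(x'-\cdot)\big)\,dx\Big|\le C^{n+1}n!^2L_0^nA.
\]
Thus $r^4A^{-1}\nabla F''$ is a Gevrey function of $(x/r,L_0t)$, and $\nabla F''=O_\cX(r^{-4}A)$. Take $F:=F'+F''$.
\end{proof}

\section{Adapted coordinates}\label{A.charts}

\begin{proof}[Proof of Lemma \ref{L.charts}]
All constants in this proof depend only on $M$.

\emph{Step 1: the charts.} Let $P=(x_*,t_*)\in\Omega_q\times[0,T]$. Take an orthonormal basis $\mathbf f_1,\mathbf f_2,\mathbf f_3$ with $\mathbf f_3$ parallel to $B(P)$. The six unit vectors $(\mathbf f_i\pm\mathbf f_{i'})/\sqrt2$, $i<i'$, make an angle of at least $\pi/4$ with the line spanned by $B(P)$. Their tensor squares form a basis of the symmetric matrices and add up to $2\Id$. Let $\bar\zeta$ be the $n$th of these vectors, and put $\bar\zeta':=\bar\zeta\times B(P)/|\bar\zeta\times B(P)|^2$. Define $\Psi$ by
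\[
\big(\Psi(y,z,t),t\big):=e^{(t-t_*)Z_0}e^{zZ_1}\big(x_*+y_1\bar\zeta'+y_2\bar\zeta,\ t_*\big).
\]
Here $t\in[0,T]$, and the rescaled variables $\hat y:=\lambda y$, $\hat z:=\omega_1z$, $\hat t:=\omega_0(t-t_*)$ have size at most $1$. Since $|u_k|\le M$, we have $|\Psi-x_*|\le C/\omega_{d'}<r$, so $\Psi$ is well defined. Because $Z_0$ and $Z_1$ commute, they correspond to $\partial_t$ and $\partial_z$. Let $\hat O$ be the class defined by the derivatives in the rescaled variables.

The point $\lambda\Psi$ is obtained by following the fields $Y\mapsto\lambda\omega_k^{-1}u_k(Y/\lambda,t)$ for the times $\hat z$ and $\hat t$. By \eqref{H1} and Lemma \ref{L.ode}, its $\hat y$-derivatives of order $i\ge1$ are bounded by $C^ii!^2$. Let $f=O_{\cX_q}(1)$. The derivative $\partial_{\hat z}^i\partial_{\hat t}^{i'}(f\circ\Psi)$ is the composition of $(Z_1/\omega_1)^i(Z_0/\omega_0)^{i'}f$ with $\Psi$. We apply Lemma \ref{L.calculus}(iii) to it in the variables $\hat y$, with $A=C^{i+i'}(i+i')!^2$, and conclude that $f\circ\Psi=\hat O(1)$. This applies to $f=B$ and to $f=Du_k/\omega_k$.

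The vectors $\partial_{y}\Psi$ satisfy the linear equations
\[
\partial_{\hat z}\partial_y\Psi=(\omega_1^{-1}DB\circ\Psi)\,\partial_y\Psi,\qquad \partial_{\hat t}\partial_y\Psi=(\omega_0^{-1}Dv\circ\Psi)\,\partial_y\Psi.
\]
Hence $\partial_{\hat z}^i\partial_{\hat t}^{i'}\partial_y\Psi$ is the product of $\partial_y\Psi$ with a matrix, which is $\hat O(C^{i+i'}(i+i')!^2)$ by Lemma \ref{L.calculus}(ii). With the bounds on the $\hat y$-derivatives, this gives $\partial_y\Psi=\hat O(1)$.

So the Jacobian matrix $(\partial_{y_1}\Psi,\partial_{y_2}\Psi,\partial_z\Psi)$ is $\hat O(1)$. At the center it equals $(\bar\zeta',\bar\zeta,B(P))$, which has determinant $1$. On a rescaled box of small fixed size it stays close to this matrix. On that box, $\Psi(\cdot,\cdot,t)$ is therefore injective, and the inverse Jacobian matrix is $\hat O(1)$.

The determinant $\Delta$ depends only on $y$, because $v$ and $B$ are divergence-free. We replace $y_2$ by $\int_0^{y_2}\Delta(y_1,s)\,ds$. This makes the determinant $1$, and it changes the fields $\partial_{y_i}$ by an $\hat O(1)$ matrix that is the identity at $P$. Finally, $\omega_1\le\lambda$ implies that $\lambda^{-1}\partial_{x_i}$ is an $\hat O(1)$-combination of the rescaled coordinate fields. Thus $\hat O\subset O_{\cX_q}$, and (ii) follows.

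\emph{Step 2: the covering.} Define the distance between two points of $U\times[0,T]$ as the infimum of the times needed to join them by a path with velocity $\sum_{X\in\cX_q}c_XX$, where $\sum_Xc_X^2\le1$. By Step 1, on a ball of fixed radius about $P$ this distance is comparable to the Euclidean distance in the rescaled coordinates of each chart at $P$.

For a small constant $\varrho$, let the points $P$ form a maximal $\varrho$-separated subset of $\Omega_q\times[0,T]$. Using a Gevrey bump in the rescaled coordinates, choose $\tilde\chi_P=O_{\cX_q}(1)$ equal to $1$ on the ball of radius $\varrho$ about $P$ and supported in the ball of radius $C_1\varrho$. Here $C_1\ge1$ does not depend on $\varrho$.

If $\varrho$ is small, the ball of radius $5C_1\varrho$ about $P$ lies in the six charts at $P$, within the region where the distances are comparable. This gives (iii). By Euclidean packing, that ball contains a bounded number of the chosen points. A greedy coloring with a bounded number $J$ of colors therefore assigns different colors to any two indices with $\dist(P,P')\le4C_1\varrho$. This gives (iv). On $\supp\tilde\chi_P$ we have $|\zeta_j-\bar\zeta|\le C\varrho$, which gives (v) for small $\varrho$.

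Finally, let $F$ be a Gevrey function with $F(s)=s^{-1/2}$ for $s\ge1$. The cutoffs $\chi_P:=\tilde\chi_P\,F\big(\sum_{P'}\tilde\chi_{P'}^2\big)$ satisfy (i).
\end{proof}

\end{document}
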